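# A uniform bound for the number of critical periods of quadratic centers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of critical periods of a center of a planar quadratic vector field is bounded by an absolute constant. We also prove Chicone's conjectured sharp bound, two, for all Loud centers outside three explicit rectangles of parameters. Finally, we prove one part of a conjecture of Marín and Villadelprat on the outer boundary and disprove the other parts.

## 1. Introduction

A *critical period* of a center is an isolated critical point of its period function. Chicone [Ch] conjectured that a quadratic center has at most two; see also [Ga, Problem 15]. This is the analogue, for periods, of Hilbert's 16th problem in degree two. Even the existence of a uniform bound has been open.

Hamiltonian centers [CG], codimension-four centers [Zh] and generalized Lotka–Volterra centers ([LLW] and the recent preprint [LL]) have no critical periods. The remaining quadratic centers are reversible. Apart from a subfamily without critical periods [GGV], they reduce to Loud's family

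$$\dot x=-y+xy,\qquad \dot y=x+Dx^2+Fy^2. \tag{1}$$

Chicone and Jacobs [CJ] showed that at most two critical periods bifurcate from the center itself, and that two do so at three "Loud points". A conjectural bifurcation diagram was proposed in [MMV]. Rojas and Villadelprat [RV] and Rojas [Ro] bounded the number that bifurcate from the outer boundary of the period annulus along certain parameter curves. The strongest general results are the following, and we use both.

**(K1)** (Mañosas–Villadelprat [MaV], after [Vi].) If $(D,F)\notin(-7,2)\times(0,4)$, the period is increasing and there is no critical period.

**(K2)** (Marín–Villadelprat [MV, Theorem A].) At every parameter outside the segments $\{-1\}\times[0,1]$ and $\{0\}\times[0,2]$, the criticality of the outer boundary is at most two. That is, at most two critical periodic orbits bifurcate from it.

On these two segments the outer boundary has a nilpotent singularity, and the methods of [MV] do not apply. Where the period is not monotone, bounds valid on the whole annulus were, to my knowledge, known only on or near special one-parameter subfamilies (for example [LLLW]).

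**Theorem A.** *There is an integer $N$ such that, for every $(D,F)\in\mathbb R^2$, the center of (1) has at most $N$ critical periods. Hence, by the results quoted above, every quadratic center has at most $N$ critical periods.*

This solves the existence problem posed in [MV].

**Theorem B.** *The number of critical periods of (1), counted with multiplicity, is at most*

1. *one, if $D\ge0$ and $F\ge3/4$;*
2. *one, if $-1\le D\le0$ and $F\ge3/2$;*
3. *two, if $D\le-1$ and $F\ge5/4$.*

The third bound is attained, since two of the three Loud points, $(-\frac32,\frac52)$ and $\bigl(\frac{-11-\sqrt{105}}{20},\frac{15+\sqrt{105}}{20}\bigr)$, are interior to that region. Together with (K1) and Lemma 1 below, Theorem B proves Chicone's conjecture outside

$$(-1,0)\times(0,\tfrac32)\ \cup\ [0,2)\times(0,\tfrac34)\ \cup\ (-7,-1]\times(1,\tfrac54).$$

We do not obtain the bound two throughout these rectangles, and our $N$ is not effective.

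**Theorem C.** *For all parameters in a neighbourhood of $(\{-1\}\times[0,1])\cup\{(0,0)\}$, the period is increasing and there is no critical period.*

This proves part (a) of the conjecture in [MV, §1]. It disproves parts (b)–(d), which predict criticality one on $\{0\}\times(0,2]$, criticality two at $(0,0)$, and a bifurcation curve ending at $(0,0)$.

For Theorem B we write the derivative of the period as a Stieltjes transform of an elementary density. Reading zeros off a branch cut goes back to Petrov [Pe], and the rule of signs for such kernels is classical [Ka]. Theorems A and C also use a comparison with the harmonic oscillator, an integral identity linking the parameters $D$ and $-1-D$, and a two-scale analysis.

## 2. Preliminaries

Put $w=1/z=1/(1-x)$, $X=w^F$ and $q=(X-1)/F$, with $q=\log w$ if $F=0$. As in [Vi, Ro], system (1) becomes $\ddot q+g(q)=0$, where

$$g=XG(z),\qquad G(z)=(1-z)(1+D-Dz).$$

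Its potential is

$$V=\int_1^w s^{2F-3}(s-1)\bigl((1+D)s-D\bigr)\,ds .$$

Write $\delta=1+2D$, $\lambda=2F-1$ and $n=2F-2$. For $F\ne0,\frac12,1$ we have $V=U(w)-U(1)$, where

$$U(w)=w^nQ(w),\qquad Q(w)=\frac{1+D}{2F}w^2-\frac\delta\lambda w+\frac Dn .$$

The periodic orbits have energies $E\in(0,E_*)$, and we set $h=E+U(1)$. The turning points are $q_-<0<q_+$, with corresponding values $w_\pm,z_\pm,X_\pm$. With $p=E-V$,

$$T(E)=\sqrt2\int_{q_-}^{q_+}p^{-1/2}dq,\qquad \sqrt2\,T'(E)=-\operatorname{fp}\!\int_{q_-}^{q_+}p^{-3/2}dq. \tag{2}$$

Here fp is Hadamard's finite part. At a simple zero of $p$ it is half a loop integral, so it depends analytically on the data. It is also the real part of the integral along a path that passes just above the zero and continues into $\{p<0\}$.

**Compact parts.** If $E_1<E_*(D_0,F_0)$, then $T$ is jointly analytic near $[0,E_1]\times\{(D_0,F_0)\}$. By Gabrielov's finiteness theorem (see [FP]), the number of isolated zeros of $T'$ in $[0,E_1]$ is then uniformly bounded for nearby parameters.

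Recall that $T'(0)=\frac{\pi}{12}(5g''^2-3g''')(0)$. This is positive at $(D,F)=(0,0)$. The next lemma follows the method of [Vi].

**Lemma 1.** *If $D\le-1$ and $0\le F\le1$, then $T'>0$ on $[0,E_*)$.*

*Proof.* Schaaf's criterion [Sc] gives $T'>0$ provided that, on the projection of the annulus, $5g''^2>3g'g'''$ where $g'>0$ and $gg''<0$ where $g'=0$. Here

$$g'=W(z):=F(1+D)+\delta(1-F)z-D(2-F)z^2 .$$

The annulus lies in $z>z_s:=(1+D)/D$, and $W(z_s)=-z_s\le0<W(1)$. So the roots of $W$ satisfy $z_1\le z_s\le z_2<1$, which gives the second condition. Also $z_1+z_2\ge0$.

For $z>z_2$ put $s_i=z/(z-z_i)$. Then $s:=s_1+s_2\ge4z/(2z-z_1-z_2)\ge2$, and

$$\frac{5g''^2-3g'g'''}{z^{2F}W^2}=2s^2+3s_1^2+3s_2^2-3(1+F)s\ge s\bigl(\tfrac72s-6\bigr)>0.\qquad\blacksquare$$

## 3. Proof of Theorem B

### 3.1. A Stieltjes representation

Say that $(D,F)$ has *property $P_k$* if there are $b_1,\dots,b_k\in[0,1/E_*]$ such that, with

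$$\mathcal D_j=(1-b_jE)\partial_E-(j+\tfrac32)b_j,$$

one of the functions $\pm\mathcal D_k\cdots\mathcal D_1T'$ is nonnegative on $(0,E_*)$ together with all its derivatives.

Such an analytic function is positive or identically zero. Moreover, $\mathcal D_jf$ is a positive multiple of $((1-b_jE)^{j+3/2}f)'$. By Rolle's theorem, $P_k$ therefore implies that $T'\equiv0$ or that $T'$ has at most $k$ zeros with multiplicity.

Since $E_*$ is lower semicontinuous, $P_k$ is a closed condition on $(D,F)$. **We may thus assume that $F$ is irrational and $D\ne0,-1$.**

**Lemma 2.** *Suppose that the inverse $q(\xi)$ of $\xi=\operatorname{sgn}(q)\sqrt V$ extends holomorphically to the upper half-plane $\mathbb H$ and continuously to $\overline{\mathbb H}$, with $q=O(1+|\xi|)$. Put $\rho(v)=\operatorname{Im}q(\sqrt v)+\operatorname{Im}q(-\sqrt v)$. Then*

$$T'(E)=\frac{3\sqrt2}4\int_{E_*}^\infty\frac{\rho(v)\,dv}{(v-E)^{5/2}} .$$

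*If $\rho$ changes sign at most $k$ times, then $P_k$ holds.*

*Proof.* Reflection and Cauchy's formula give $q''(\xi)=\frac2\pi\int_{\mathbb R}(t-\xi)^{-3}\operatorname{Im}q(t)\,dt$. Insert this in the derivative of $T=\sqrt2\int_0^\pi q'(\sqrt E\cos\phi)\,d\phi$, and use

$$\int_0^\pi(t-\sqrt E\cos\phi)^{-2}d\phi=\pi|t|(t^2-E)^{-3/2}.$$

This gives the formula. Next,

$$\mathcal D_j(v-E)^{-j-3/2}=(j+\tfrac32)(1-b_jv)(v-E)^{-j-5/2}.$$

Take the $1/b_j$ to be the points where $\rho$ changes sign, with any unused ones equal to $E_*$. ∎

### 3.2. The real locus of $U$

Work in the sector $0<\arg w<\Theta$, where $\Theta=\pi$ if $-1<D<0$ and $\Theta=2\pi$ otherwise. The critical points of $U$, namely $1$ and $w_2=D/(1+D)$, do not lie in this open sector. On the rays $\arg w=\pi$ and $\arg w=2\pi$, the function $U$ is real only at its zeros.

Call the components of $\{\operatorname{Im}U=0\}$ in the sector *arcs*. Along an arc, $U$ is strictly monotone. Each end tends to $0$, to $\infty$, to a positive critical point, or to a zero of $U$ on the upper side. Exactly one arc ends at each positive critical point. If $F>1$, one arc leaves $0$ in each direction $j\pi/n$ inside the sector.

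Call a component of $\{\operatorname{Im}U\ne0\}$ a *cell* if its closure misses the open upper side. The map $U$ sends a cell properly and without critical points onto a half-plane, hence conformally. The inverse extends continuously to the closed half-plane, because the fibres of $U$ are discrete. By injectivity, a cell has opening $\pi/(2F)$ at infinity, which is $\pi/2$ in terms of $\arg X$.

Suppose that both components adjacent to $w=1$ are cells, and that their common arc runs to infinity. Then $V$ maps their union with this arc conformally onto $\mathbb C\setminus[0,\infty)$, and Lemma 2 applies.

On a ray $\arg X=k\pi$, that is $w=re^{i\theta}$ with $\theta=k\pi/F$, the leading term of $U$ is real. Therefore

$$\operatorname{Im}U=r^n\Bigl(\frac\delta\lambda\, r\sin\theta-\frac Dn\sin2\theta\Bigr). \tag{3}$$

This has at most one positive zero, which is simple. So:

> **(R)** An arc meets each ray $\arg X=k\pi$, $k\ge1$, at most once, and transversally.

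### 3.3. Parts 1 and 2

**Let $D>0$ and $F>3/4$.** Then $0<w_2<1$, and $U$ increases along the arc $\Gamma$ leaving $w_2$. We claim that $\Gamma$ runs to infinity.

It cannot end at $1$, because $U(1)<U(w_2)$. To reach the upper side it would first cross $\arg w=\pi$, so $U$ would vanish on it twice. It cannot end at $0$ if $F>1$, because then $U(w_2)>U(0)=0$. If $F<1$, then $|n|<\frac12$, so $U$ is not real in the sector near $0$. This proves the claim.

Thus Lemma 2 applies, with two cells between $[w_2,\infty)$ and $\Gamma$. The density $F\rho$ is $\operatorname{Im}X$ along $\Gamma$, where $\arg X$ runs from $0$ to $\pi$. By (R), it changes sign at most once.

**Let $-1<D<0$ and $F>3/2$.** Along the arc $\Gamma$ leaving $0$ in the direction $\pi/n$, the function $U$ increases from $0$. Since $U(1)<0$, this arc runs to infinity. Lemma 2 applies, and again $F\rho$ is $\operatorname{Im}X$ along $\Gamma$. Now $\arg X$ runs from $\frac\pi2+\frac\pi n<\frac{3\pi}2$ to $\pi$. By (R), there is at most one sign change.

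### 3.4. Part 3

Let $D<-1$ and $F>5/4$, so that $w_2>1$. On the positive axis, $U$ decreases from $0$ to $h_1=U(1)$, increases to $h_2=U(w_2)$, and then decreases to $-\infty$. Consider these arcs:

- $\Gamma_1$ leaves $w_2$, with $U$ increasing;
- $\Gamma_2$ leaves $1$, with $U$ decreasing;
- $\Gamma_3$ leaves $0$ in the direction $\pi/n<2\pi$, with $U$ increasing;
- if $F>2$, $\Gamma_4$ leaves $0$ in the direction $2\pi/n<\pi$, with $U$ decreasing.

Monotonicity of $U$ forces $\Gamma_2$ and $\Gamma_3$ to run to infinity. So do $\Gamma_1$, which $\Gamma_2$ separates from $0$ and the upper side, and $\Gamma_4$, which $\Gamma_3$ separates from the positive axis.

Put $\Gamma_0=[w_2,\infty)$ and let $C_j$ be the cell between $\Gamma_{j-1}$ and $\Gamma_j$. Then $\arg X\to j\pi/2$ along $\Gamma_j$. Let $X_j=X\circ(U|_{C_j})^{-1}$. It is defined on the closed lower half-plane for odd $j$, and on the closed upper half-plane for even $j$.

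Let $Y_1(v)$ for $v\ge h_2$, and $Y_3(v)$ for $v\ge0$, be the values of $\operatorname{Im}X$ on $\Gamma_1$ and $\Gamma_3$ where $U=v$. Extend both by zero. Lemma 2 applies, with $F\rho(v-h_1)=Y_1(v)+Y_3(v)$.

By (R), $Y_1>0$ for $v>h_2$. On $\Gamma_3$, $\arg X$ runs from $\frac\pi2+\frac\pi n\in(\frac\pi2,\frac{5\pi}2)$ to $\frac{3\pi}2$. So $Y_3$ is either negative throughout or changes sign once, from $+$ to $-$. It is negative exactly where $\pi<\arg X<2\pi$.

It therefore suffices to prove the following.

> **Claim.** On $v>\max(0,h_2)$, the sum $Y_1+Y_3$ can change sign only from $-$ to $+$.

Indeed, the sign pattern of $\rho$ is then contained in $(+,-,+)$.

We use a standard consequence of the Phragmén–Lindelöf principle:

> **(P)** Let $\Psi$ be nonconstant, holomorphic on $\mathbb H$, continuous on $\overline{\mathbb H}$, and $O(|v|^a)$ at infinity with $a<1$. If $\operatorname{Im}\Psi\ge0$ on $\mathbb R$, then $\operatorname{Im}\Psi>0$ on $\mathbb H$. Hence $\Psi'>0$ on every open interval where $\Psi$ is real.

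**Proof of the claim for $F>2$.** On $\Gamma_4$ we have $\pi/F<\arg w<\pi$, the first inequality by (R).

The zeros of $Q$ are positive, or of the form $r_1e^{\pm i\beta}$ with $0<\beta<\pi/2$. In the second case, the reality of the critical points gives $\sin\beta\le1/(n+1)$, so $2\beta<\pi/F$. In both cases a point $w\in\Gamma_4$ is farther than $|w|$ from each zero. Thus $|U(w)|>|U(|w|)|$, and so $U(|w|)>U(w)$ on $\Gamma_4$.

This gives $|X_4(v)|<X_1(v)$ for $v<h_1$. By continuity from $v=0^-$, it also gives $|X_4(v)|<X_3(v)$ for $h_1<v<0$.

Define

$$\Psi(v)=\frac1{2i}\Bigl(X_2(v)+X_4(v)-\overline{X_1(\bar v)}-\overline{X_3(\bar v)}\Bigr)=O(|v|^{1/2}).$$

On $\mathbb R$ we have $2\operatorname{Im}\Psi=\operatorname{Re}(X_1-X_2+X_3-X_4)$, and this is nonnegative:

- For $v<h_1$, we have $X_2=X_3$ and $X_1>|X_4|$.
- For $v>h_1$, we have $X_1-X_2\ge0$. Also $X_3>|X_4|$ if $v<0$, and $X_3=X_4$ if $v>0$.

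Since $\Psi=Y_1+Y_3$ for $v>\max(0,h_2)$, this sum is increasing there by (P).

**Proof of the claim for $5/4<F<2$.** With $\gamma=-(1+D)/(2F)>0$,

$$\frac{dU}{dX}=-2\gamma X\Pi,\qquad \Pi=(1-1/w)(1-w_2/w).$$

First we show that $\operatorname{Im}(X\Pi)>0$ when $\operatorname{Re}X\ge w_2^F$ and $\phi=\arg X\in(0,\pi/2)$. Let $Z$ be $X$ or $X/w_2^F$, so $\operatorname{Re}Z\ge1$. By convexity of the tangent,

$$\log|Z|\ge-\log\cos\phi\ge\phi\tan(\phi/2).$$

Hence $\arg\log Z\le(\pi-\phi)/2$. The identity $1-Z^{-1/F}=F^{-1}\log Z\int_0^1Z^{-t/F}dt$ now gives

$$0<\arg(1-Z^{-1/F})<(\pi-\phi)/2 .$$

So $0<\arg(X\Pi)<\pi$, as asserted. Consequently $\operatorname{Re}U$ is strictly increasing along upward vertical half-lines starting at real points $X\ge w_2^F$.

For $k=1$, both terms of (3) are negative. Hence $0<\arg X<\pi$ on $\Gamma_2$. For $v<h_1$, the preceding paragraph rules out $\operatorname{Re}X_2(v)=X_1(v)$. By continuity from $v=h_1$, it follows that $\operatorname{Re}X_2<X_1$.

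Now set

$$\Psi(v)=-\tfrac14\Bigl(X_2(v)-\overline{X_1(\bar v)}\Bigr)^2-\frac v\gamma=O\bigl(|v|^{1-1/(2F)}\bigr).$$

This function is real for $v>h_1$. For $v<h_1$ it has imaginary part $\frac12(X_1-\operatorname{Re}X_2)\operatorname{Im}X_2>0$. By (P),

$$(Y_1^2)'>1/\gamma\quad\text{for }v>h_2 .$$

On the other hand, at a point of $\Gamma_3$ with $\theta=\arg w$,

$$|(Y_3^2)'|\le\frac{2|Y_3|}{|dU/dX|}=\frac{|\sin F\theta|}{\gamma|\Pi|}.$$

Where $Y_3<0$ we have $\pi/2<\theta<8\pi/5$. If $\theta\le3\pi/2$, then $|\Pi|\ge1$. Otherwise $|\Pi|\ge\sin^2\theta>0.9$, while $15\pi/8<F\theta<2\pi$ gives $|\sin F\theta|<0.4$. In both cases $(Y_3^2)'\le1/\gamma$.

Thus $Y_1^2-Y_3^2$ is increasing on the half-line where $v>h_2$ and $Y_3<0$. This proves the claim, and Theorem B. ∎

## 4. Comparison with the harmonic oscillator

From now on $F>0$. If $F>1$ and $-1<D<0$, we extend $T$ to $E\ge V|_{w=0}$ by taking $q_-=-1/F$ in (2).

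We work with sequences $(D,F,E)$ such that $(D,F)\to(D_0,F_0)$, and pass to subsequences freely. Assertions hold for all large indices, and $c,C$ are positive constants independent of the index. For $-1<D<0$ put

$$r_0=-D/(1+D),\qquad \sigma=w_-/r_0 .$$

**Proposition 3.** *We have $T'(E)>0$ in each of these cases:*

- *(a) $D_0=-1$, $0\le F_0\le1$ and $w_+\to\infty$ (the extended $T$ is allowed);*
- *(b) $D_0=F_0=0$ and $E\to\infty$;*
- *(c) $D\to0^-$, $0<F_0<1/3$ and $\sigma\to0$.*

*We have $T'(E)<0$ in this case:*

- *(d) $D\to0^-$, $F>1$, $F_0\le3/2$, $E<E_*$, and either $\sigma\to0$, or $F_0=1$ and $\sigma\le1$.*

*Proof.* In all cases $E\ge c$. Let $G_+=G(z_+)>0$ and

$$p_0=G_+\frac{X_+^2-X^2}{2F}.$$

Then $p-p_0$ vanishes to second order at $q_+$, and $\operatorname{fp}\int_{-1/F}^{q_+}p_0^{-3/2}dq=0$. So for $q_-<b<q_+$,

$$\sqrt2\,T'=\int_b^{q_+}\bigl(p_0^{-3/2}-p^{-3/2}\bigr)dq+\int_{-1/F}^bp_0^{-3/2}dq-\operatorname{fp}\!\int_{q_-}^bp^{-3/2}dq. \tag{4}$$

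For $b=0$ write the right side as $R+M-L$, and put $\Lambda=L-E^{-3/2}/F$. We will use

$$p-p_0=\int_{z_+}^zs^{-2F-1}\bigl(G(s)-G_+\bigr)ds, \tag{5}$$

and $p_0(q)\le p_0(0)+G_+|q|$ for $q\le0$.

Finally, let $\eta(v)=1/|g|$ at the point $q<0$ where $V=v$. Then

$$L=\operatorname{fp}\!\int_0^E\eta(v)(E-v)^{-3/2}dv,\qquad \eta'=-g'/|g|^3 .$$

**Step 1: the right side in case (a).** Here $G_+\to0$, and $G(s)-G_+=(s-z_+)(1-s+o(1))$ uniformly for $s\le1$. By (5), we have $p\ge p_0$ for $q\ge0$, and $p_0(0)\le E-c$. Also $p-p_0\ge cw^{2F-1}$ for $4\le w\le w_+/2$. Therefore

$$R\ge cE^{-5/2}\int_4^{w_+/2}w^{3F-2}dw. \tag{6}$$

If $F_0>0$, then $p_0\le E$ on $[-1/F,0]$, and so

$$\sqrt2\,T'\ge R-\Lambda. \tag{7}$$

**Step 2: the right side in cases (b) and (c).** Put $t=\log w$. For $0\le t\le t_+$, formula (5) gives

$$0\le p_0-p\le Ce^{-(1-2F)t}\min(1,t_+-t)^2 .$$

Since $V$ is convex in $t\ge0$, we also have $p\ge E(1-t/t_+)$. Hence

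$$|R|\le CE^{-5/2}\int_0^{t_+}e^{-(1-3F)t}\,\frac{\min(1,t_+-t)^2}{(1-t/t_+)^{5/2}}\,dt\le CE^{-5/2}. \tag{8}$$

Moreover $p_0\le E+C(1+|q|)$ for $q\le0$.

**Step 3: cases (a) and (b) with $F_0=0$.** By Steps 1 and 2,

$$R\ge-o(1)E^{-2},\qquad p_0\le E+o(1)\sqrt E\,(1+|q|)\quad(q\le0).$$

On the part of the orbit with $z\ge1+c$ we have $V\asymp z^{1-2F}(1+|D|z)$. We also have $Vg'\le Cg^2$ there. Indeed, $g'=W<0$ if $Dz\ge3/4$. Otherwise $|g|\asymp z^{1-F}(1+|D|z)$ and $g'\le Cz(1+|D|z)$.

It follows that $\eta(v)\le\eta(E)(E/v)^C$ on $[E/2,E]$. So for a fixed $\vartheta<1$ close to $1$,

$$\operatorname{fp}\!\int_{\vartheta E}^E\frac{\eta(v)\,dv}{(E-v)^{3/2}}\le\frac{\eta(E)}{\sqrt E}\Bigl(-\frac2{\sqrt{1-\vartheta}}+C\sqrt{1-\vartheta}\Bigr)\le0 .$$

Let $q_1<0$ satisfy $V(q_1)=\vartheta E$, with corresponding values $z_1$ and $X_1$. On $[q_1,0]$ we have $V\le CE(z/z_1)^{1-2F}$. Thus

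$$L\le E^{-3/2}\int_{q_1}^0(1+CV/E)\,dq\le E^{-3/2}(|q_1|+C_1X_1).$$

Also $|q_1|\le C\log(2+E)$ and $X_1\ge cE^{-1/4}$.

The interval $[-1/F,0]$ has length $|q_1|+X_1/F$. Restricting $M$ to $|q|\le|q_1|+(C_1+1)X_1$, we obtain

$$\sqrt2\,E^{3/2}T'\ge X_1-o(1)E^{-1/2}\log^2(2+E)>0 .$$

**Step 4: case (c), and case (a) with $0<F_0<1/2$ and $E\to\infty$.** Put $y=X/X_-$ and $k=2/F_0-2>2$. Then $V/E\to y^{-k}$, locally uniformly for complex $y$ near $[1,\infty)$.

For $1\le y\le1/X_-$ we have $V/E\le Cy^{2-2/F}$ in case (a), and $V/E\le Cy^{2-1/F}$ in case (c). Both bounds are uniformly integrable at infinity. By dominated convergence,

$$\frac{FE^{3/2}\Lambda}{X_-}\to\operatorname{fp}\!\int_1^\infty\bigl[(1-y^{-k})^{-3/2}-1\bigr]dy-1=\frac{\Gamma(-\frac1k)\Gamma(-\frac12)}{k\,\Gamma(-\frac12-\frac1k)}<0 .$$

In case (a), (7) gives $T'>0$. In case (c), Step 2 gives $\sqrt2\,T'\ge cX_-E^{-3/2}-CE^{-5/2}$. This is positive, because $EX_-\ge cw_-^{3F-1}\to\infty$.

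**Step 5: the rest of case (a).** Three possibilities remain.

*(i) $F_0\ge1/2$, and $(1-2F)E$ is bounded above.* Since $E=o(w_+^{2F})$ and $E^{1-2F}\le C$, estimate (6) gives $E^2R\to\infty$.

On the left side, $V\le Cz^\beta$ with $\beta=\min(1,(8-6F)/5)$. (If $F<1/2$, use $z\le CE$, which makes $z^{1-2F}$ bounded.) For $z\ge1+c$ we have $\eta\le Cz^{F-2}$ and $|\eta'|\le Cz^{3F-4}$. Therefore $\eta\le Cv^{-3/2}$ on $(0,E]$, and $|\eta'|\le Cv^{-5/2}$ on $[E/2,E]$. For the extended $T$, set $\eta=0$ beyond $V|_{w=0}$. The same bounds show that $\eta$ remains $C^1$.

Splitting $L$ at $v=E/2$ now gives $\Lambda\le CE^{-2}$. By (7), $T'>0$.

*(ii) $F_0=1/2$, and $\kappa E\to+\infty$, where $\kappa=1-2F$.* Then $h>0$, since $|U(1)|\le C/\kappa$. By Lemma 1 we may assume $D>-1$. On the ray $\arg w=\theta:=\pi/(1-\kappa)$,

$$p=h+c_1r^{2F}+c_2e^{-i\kappa\theta}r^{-\kappa}+c_3e^{-2i\kappa\theta}r^{-1-\kappa},\qquad c_1,c_2,c_3>0 .$$

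So $-2\kappa\theta<\arg p<0$ there.

Go around the sector $0<\arg w<\theta$, passing above the two real zeros. Along the real axis, the large arc, the ray and the small arc, $\arg p$ changes by $-2\pi$, $\pi$, $-2\kappa\theta$ and $(1+\kappa)\theta$. The sum is zero, so $p$ has no zeros inside. We may therefore rotate the path in (2) to the ray, where $dq=i|dq|$. This gives

$$\sqrt2\,T'=\int\operatorname{Im}\bigl(p^{-3/2}\bigr)|dq|>0 .$$

*(iii) $0<F_0<1/2$, and $E$ is bounded.* Then $L$ is bounded. If $F_0\ge1/3$, then $R\to\infty$ by (6), and we are done.

Let $F_0<1/3$ and $\kappa=1-2F_0$, and suppose that $h\to h_0$. Then

$$p\to\bar p=h_0+\frac{w^{-\kappa}}\kappa-\frac{w^{-1-\kappa}}{1+\kappa},$$

and (5) gives $p_0\to h_0$. So $h_0\ge0$. If $h_0=0$, then $M\to\infty$. If $h_0>0$, Fatou's lemma applied to $R$ gives

$$\liminf\sqrt2\,T'\ge\operatorname{Re}\int_0^\infty\bigl(h_0^{-3/2}-\bar p^{-3/2}\bigr)w^{F_0-1}dw,$$

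where the path passes above the zero of $\bar p$.

Rotate the path to $\arg w=\pi/(1+\kappa)$. The changes of $\arg\bar p$ around the sector are $-\pi,0,0,\pi$, so no zero is crossed. The large arc contributes nothing, since $F_0<\kappa$. On the ray, $|\bar p|>h_0$ and $\beta:=-\arg\bar p\in(0,\pi/2)$. With $\phi=F_0\pi/(1+\kappa)<\pi/2$, the real part of the integrand is a positive multiple of

$$h_0^{-3/2}\cos\phi-|\bar p|^{-3/2}\cos(\phi+\tfrac32\beta)>0 .$$

**Step 6: case (d).** Here $G$ is decreasing on $z>0$, so $p\le p_0$ on the whole orbit. In (4), take $b$ at $w=Kw_-$, with $K$ fixed. The first term is nonpositive, and the second is $O(w_-^F)$. Moreover,

$$p|_{w=w_-y}=w_-^n|D|\int_1^ys^{n-1}(1-w_-s)(1+\sigma s)\,ds .$$

Let $\sigma\to\sigma_0$ and $n\to n_0$. The last integral in (4) equals $w_-^F(w_-^n|D|)^{-3/2}(J_K+o(1))$, where

$$J_K=\operatorname{fp}\!\int_1^Ky^{n_0/2}\Bigl(\int_1^ys^{n_0-1}(1+\sigma_0s)\,ds\Bigr)^{-3/2}dy .$$

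Since $w_-^n|D|\to0$, it suffices to find $K$ with $J_K>0$.

If $\sigma_0=0$, then $J_K\to+\infty$ as $K\to\infty$, because $n_0\le1$. If $\sigma_0>0$, then $n_0=0$, and the inner integral lies strictly below its tangent at $y=1$. As $\operatorname{fp}\int_1^\infty(y-1)^{-3/2}dy=0$, we get $J_\infty>0$. ∎

**Proof of Theorem C.** By (K1) we need only consider $F>0$. At each limit parameter, $T'>0$ on $[0,E_*)$ by Lemma 1, or by (K1) and $T'(0)>0$. This persists on compact parts. A sequence of orbits leaving all compact parts falls under Proposition 3(a) or 3(b). ∎

The same argument shows that the extended $T$ is increasing for all parameters near $\{-1\}\times[0,1]$.

## 5. An identity linking two centers

Let $-1<D<0$ and $0<F<3/2$, and put $\omega=e^{2\pi iF}$. On the negative axis,

$$V(re^{i\pi})=A+\omega V^*(r),\qquad V^*(r)=\int_{r_0}^rs^{2F-3}(s+1)\bigl((1+D)s+D\bigr)ds,$$

where $A$ is a complex constant. The substitution $r=r_0w$ turns $V^*$ into a positive multiple of the potential with parameters $(-1-D,F)$. So, up to positive rescalings,

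$$S(v)=\sqrt2\int_{V^*<v}(v-V^*)^{-1/2}r^{F-1}dr$$

is the extended period function of that center. Put $S=0$ for $v<0$.

**Lemma 4.** *Suppose that $S$ is nondecreasing and that $E\in(0,E_*)$ is not on the half-line $A+\omega[0,\infty)$. Then*

$$T'(E)=\frac1\pi\int_{[0,\infty)}\frac{\operatorname{Im}(A+\omega v)}{|A+\omega v-E|^2}\,dS(v).$$

*Proof.* Go around the upper half of the $w$-plane, passing above $w_\pm$. The argument of $V-E$ changes by $-2\pi$ along the positive axis and by $2F\pi$ along the large arc. The negative axis and the small arc together contribute $(2-2F)\pi$: this comes from the arc if $F<1$, and from the axis if $F>1$. The total is zero, so $V-E$ has no zeros inside.

Rotate the path in (2) to the negative axis. With $\zeta=(E-A)/\omega$,

$$T'=-\frac1{\sqrt2}\operatorname{Im}\Bigl(\frac1\omega\int_0^\infty(V^*-\zeta)^{-3/2}r^{F-1}dr\Bigr).$$

Now $\int_a^\infty(v-a)^{-1/2}(v-\zeta)^{-2}dv=\frac\pi2(a-\zeta)^{-3/2}$. By Fubini's theorem and an integration by parts, the inner integral equals

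$$\frac{\sqrt2}\pi\int_0^\infty\frac{S(v)\,dv}{(v-\zeta)^2}=\frac{\sqrt2}\pi\int\frac{dS(v)}{v-\zeta}.\qquad\blacksquare$$

**Corollary 5.** *Let $D<0$, with $(D,F)$ sufficiently close to $\{0\}\times[\frac13,1]$.*

1. *If $\frac12\le F\le1$, then $T'<0$.*
2. *If $F<\frac12$, then $T'$ has at most one zero with $\sigma<e^{-5}$.*
3. *If $F>1$, then $T'$ has at most one zero with $\sigma\ge1$.*

*Proof.* By Section 4, $dS$ is a positive measure.

In case 1 we have $\operatorname{Im}V<0$ on the negative axis. Indeed, for $\frac12<F<1$ each term of $U(re^{i\pi})$ is a positive multiple of $\omega$. For $F=\frac12$ and $F=1$, the imaginary part is $-\delta\pi$ and $D\pi$ respectively.

In cases 2 and 3, the real function $U(re^{i\pi})/\omega$ has minimum

$$v_0=r_0^\lambda\frac{\lambda+\delta}{\lambda(1-\lambda^2)}<0,$$

and $h\cos2\pi F<0$ on the annulus. With $c_F=|\cos2\pi F|$ and $t=1/|h|$, Lemma 4 reads

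$$h^2T'=\frac{\sin2\pi F}\pi\int_{[v_0,\infty)}\frac{v\,dS(v-v_0)}{1+2c_Fvt+v^2t^2}.$$

The $t$-derivative of the integrand has the sign of $-v^2(c_F+vt)$. So $T'$ has at most one zero in the range $c_F|h|>|v_0|$. It remains to check this inequality, using

$$h=U(\sigma r_0)=(\sigma r_0)^\lambda\Bigl(\frac{|D|\sigma}{1+\lambda}-\frac\delta\lambda+\frac{1+D}{(1-\lambda)\sigma}\Bigr).$$

In case 2 we may assume $\kappa=-\lambda\le2/5$. Then $h\ge\sigma^{-\kappa}r_0^\lambda\delta/\kappa\ge\sigma^{-\kappa}|v_0|$, and $c_F=\cos\pi\kappa\ge1-2\kappa\ge e^{-5\kappa}$.

In case 3, $|h|$ increases with $\sigma$. At $\sigma=1$ and for small $n$,

$$\frac h{v_0}=1+\frac{2\delta(\lambda^2-1)}{\lambda+\delta}\ge1+n>\frac1{\cos\pi n}.\qquad\blacksquare$$

## 6. Two scales near $D=0$

**Proposition 6.** *Let $0<F_0\le3/2$ with $F_0\ne1$, and let $\sigma_0>0$. For $(D,F)$ near $(0,F_0)$, the following are uniformly bounded:*

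1. *the number of critical periods, if $D\ge0$ and $F_0<1$;*
2. *the number of critical periods with $\sigma\ge\sigma_0$, if $D<0$ and $F\notin[\frac12,1]$.*

### 6.1. Normalization

Let $\ell(y)=(1-y^{-\lambda})/\lambda$, with $\ell=\log y$ if $\lambda=0$. In both cases we have $\lambda h<0$ on the annulus when $\lambda\ne0$. This follows from $h>U(1)>0$ if $F<\frac12$, from $h<U(w_2)\le0$ if $\frac12<F<1$, and from $h<U(0)=0$ if $F>1$.

We can therefore write

$$w^{2-2F}p=\delta w\,\ell(w/\varepsilon)-\frac{1+D}{2F}w^2+\frac D{2-2F},$$

where $u=-\log\varepsilon$ is a regular increasing parameter for the orbits. Rescale $w$ and $\varepsilon$ by $2F\delta/(1+D)$. Up to a constant factor, the period becomes

$$\mathcal T(u,a)=\int P^{-1/2}dw,\qquad P=w\,\ell(w/\varepsilon)-w^2+a,\qquad a\asymp\frac D{1-F}.$$

Bounded $u$ corresponds to compact parts. Put

$$f=\partial_u\mathcal T(u,a),\qquad f_0=\partial_u\mathcal T(u,0),\qquad f_1=f-f_0,\qquad \alpha=a/\varepsilon .$$

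Let $\lambda_0=2F_0-1$, and let $\varpi(y)$ be $y\ell(y)$ at $\lambda=\lambda_0$. Then $\varpi(1)=0$, $\varpi'(1)=1$ and $\varpi''=(1-\lambda_0)y^{-1-\lambda_0}$. If $F_0<1$, then $\varpi$ has a nondegenerate minimum $-\alpha_*<0$. If $F_0>1$, then $\varpi$ increases from $-\infty$, and we put $\alpha_*=\infty$.

For $\alpha<\alpha_*$ let $y(\alpha)$ be the largest zero of $\varpi+\alpha$, and define the analytic function

$$\psi(\alpha)=-\tfrac12\operatorname{fp}\!\int_{y(\alpha)}^\infty(\varpi+\alpha)^{-3/2}dy .$$

Since $\varpi$ lies strictly on one side of its tangent $y-1$, we have $\psi(0)\ne0$.

**Lemma 7.** *Let $(\varepsilon,F)\to(0,F_0)$. For every $j\ge0$, uniformly on compact subsets of $\alpha<\alpha_*$,*

$$\partial_u^j\partial_a\mathcal T=\varepsilon^{-1/2}\bigl[(\alpha\partial_\alpha+\tfrac12)^j\psi(\alpha)+o(1)\bigr].$$

*Proof.* Put $y=w/\varepsilon$. We have $\partial_uP=wy^{-\lambda}$ and $\partial_u^2P=-\lambda\partial_uP$. So the left side is a linear combination of the integrals

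$$\operatorname{fp}\!\int(\partial_uP/P)^iP^{-3/2}dw,\qquad 0\le i\le j .$$

As $(y,F)\to(\infty,F_0)$, we have $y\ell'/\ell\to\kappa_0:=\max(0,-\lambda_0)<1$. Let $b\ge c$ be the large solution of $b=\ell(b/\varepsilon)$. Split the integrals at $K\varepsilon$ and $b/2$, with $K$ large.

On $[K\varepsilon,b/2]$ we have $w/\ell(w/\varepsilon)\le(w/b)^c\le2^{-c}$. Hence $P\ge cw\ell\ge c'w$, and $0<\partial_uP\le CP$. This range contributes $O((K\varepsilon)^{-1/2})$.

For $w=bt\ge b/2$, the function $P/b^2$ converges analytically to $t^{1+\kappa_0}-t^2$, which has a simple zero at $t=1$. Also $\partial_uP/b^2$ stays bounded. This range contributes $O(b^{-2})=O(1)$.

For $y\le K$ we have $P/\varepsilon\to\varpi+\alpha$ analytically. Letting $K\to\infty$, we obtain the integrals that give $\partial_u^j\bigl(\varepsilon^{-1/2}\psi(a/\varepsilon)\bigr)$. ∎

### 6.2. The unperturbed term

The next lemma is uniform across the isochronous value $F=1/4$ and the resonance $F=1/2$.

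**Lemma 8.** *Let $F\to F_0>0$ and $u_k\to\infty$. Along a subsequence, either $f_0\equiv0$, or $f_0(u_k+t)/f_0(u_k)$ converges in $C^\infty_{\rm loc}(\mathbb R)$ to a positive nonincreasing analytic function.*

*Proof.* With $w=\varepsilon e^\xi$,

$$\mathcal T(u,0)=\int\frac{d\xi}{\sqrt{e^u\varphi(\xi)-1}},\qquad\varphi(\xi)=\frac{e^{-\xi}-e^{-2F\xi}}{2F-1}.$$

Rescaling $\xi$ by $2F$ exchanges $F$ and $1/(4F)$, up to a constant factor and a shift of $u$. So we may assume $\lambda\ge0$.

*Suppose $\lambda_0>1$.* Split the integrals as in Lemma 7. For $f_0$ and its derivatives, the middle range contributes $O(\varepsilon^{1/2}K^{1/2-\lambda})$ and the right range $O(\varepsilon^\lambda)$. Hence $f_0^{(j)}=\varepsilon^{1/2}\bigl((-\frac12)^jc_0+o(1)\bigr)$, where

$$c_0=-\tfrac12\operatorname{fp}\!\int_1^\infty y^{1-\lambda_0}\varpi^{-3/2}dy=\sqrt{\pi\lambda_0}\;\frac{\Gamma(1-\frac1{2\lambda_0})}{\Gamma(\frac12-\frac1{2\lambda_0})}>0 .$$

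The limit is $e^{-t/2}$.

*Suppose $\lambda_0\le1$,* so that we may assume $0\le\lambda\le3/2$. Let $\mathcal C$ be the curve $\xi=r+i\theta$ given by

$$e^{\lambda r}=\frac{\sin2F\theta}{\sin\theta},\qquad\theta\text{ between }\pi/F\text{ and }\pi .$$

For $\lambda=0$ this means $r=\theta\cot\theta$, and for $\lambda=1$ it means the line $\theta=\pi$. On $\mathcal C$, the function $\varphi$ is real and has no zeros or critical points, because $\lambda\theta\le3\pi/2$. It runs from $-\infty$ to $0$. Parametrize $\mathcal C$ by $\varphi(\xi(s))=-e^{-s}$.

Around the region between $\mathbb R$ and $\mathcal C$, the argument of $e^u\varphi-1$ changes by $-2\pi$ along $\mathbb R$, by $2\pi$ at the left end, and not at all elsewhere. So we may move the integral for $f_0$ to $\mathcal C$. We get

$$f_0=\pm\tfrac12\,\mathcal K*\operatorname{Im}Z,\qquad Z=\xi'(s),\qquad\mathcal K(u)=e^u(1+e^u)^{-3/2}.$$

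The function $Z=-\varphi/\varphi'$ satisfies the real equation

$$Z'=\mathcal P(Z):=-Z(Z-1)(2FZ-1).$$

So either $\operatorname{Im}Z\equiv0$, in which case $f_0\equiv0$, or $\mu=|\operatorname{Im}Z|$ is everywhere positive.

In the second case, $r\to+\infty$ as $s\to\infty$, uniformly in $\lambda$. Hence $Z=(1-\lambda/(e^{\lambda\xi}-1))^{-1}\to1$, and

$$\frac{\mu'}\mu=\frac{\mathcal P(Z)-\mathcal P(\bar Z)}{Z-\bar Z}\to-\lambda\le0,$$

uniformly in $\lambda$.

We have $|\mathcal K'|\le\mathcal K$, and $|\mathcal K(u+\zeta)|\le C\mathcal K(u)$ for complex $|\zeta|\le1$. So the normalized translates of $\mathcal K*\mu$ form a normal family on a strip, with limits that are positive on $\mathbb R$.

Choose a cutoff $\chi$ equal to $1$ for $s\le u_k/4$ and to $0$ for $s\ge u_k/2$, with $\chi'=O(1/u_k)$. At $u_k+t$,

$$(\mathcal K*\mu)'=\mathcal K'*(\chi\mu)+\mathcal K*\bigl((1-\chi)\mu\bigr)'\le o(1)\,\mathcal K*\mu,$$

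because $\mathcal K'<0$ for large arguments. So the limits are nonincreasing. ∎

### 6.3. Proof of Proposition 6

By Lemma 8 there is $u_0$ such that, for $F$ near $F_0$, either $f_0\equiv0$, or $f_0\ne0$ and $f_0'/f_0\le\frac18$ on $u\ge u_0$. This settles $a=0$, so assume $a\ne0$. Considering $f_1/f_0$, we get:

> **(Z)** On an interval in $u\ge u_0$ where $f_1\ne0$ and $f_1'/f_1\ge\frac14$, the function $f$ has at most one zero.

Integrating Lemma 7 in $a$ gives

$$f_1^{(j)}=a\varepsilon^{-1/2}\bigl(\chi_j(\alpha)+o(1)\bigr),\qquad\chi_j=(\alpha\partial_\alpha+\tfrac12)^{j+1}\int_0^1\psi(t\alpha)\,dt. \tag{9}$$

Here $\chi_j(0)=2^{-j-1}\psi(0)\ne0$. We treat three ranges of $\alpha=ae^u$.

*Small $\alpha$.* If $\alpha_0$ is small and $u_0$ is large, then (9) shows that (Z) applies on $\{u\ge u_0,\ |\alpha|\le\alpha_0\}$.

*$\alpha$ in a compact subset of $(-\infty,\alpha_*)\setminus\{0\}$.* Take any sequence $(a,F)\to(0,F_0)$. Put $u_k=-\log|a|$ and $u=u_k+t$, so that $\alpha=\pm e^t$. Divide $f$ by $|f_0(u_k)|+\sqrt{|a|}$. By Lemma 8 and (9), a subsequence converges in $C^\infty_{\rm loc}$ to

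$$A_0\Phi(t)+A_1e^{t/2}\chi_0(\pm e^t),\qquad|A_0|+|A_1|=1,$$

with $\Phi$ positive, nonincreasing and analytic. Letting $t\to-\infty$ shows that this analytic limit is not identically zero. Hence the number of zeros in the compact range stays bounded along the subsequence. As the sequence was arbitrary, this number is uniformly bounded.

These two ranges prove part 2. Indeed, $y(\alpha)/|\alpha|\to0$ as $|\alpha|\to\infty$, and $w_-$ decreases with $u$. So $\sigma\ge\sigma_0$ confines $\alpha$ to a bounded interval. In part 2 we also have $\alpha<0$ or $\alpha_*=\infty$.

*$\alpha$ near $\alpha_*$, with $D>0$.* Let $-\Delta$ be the local minimum of $P/\varepsilon$ near the minimum point of $\varpi$. The annulus corresponds to $\Delta>0$, and $\partial_\alpha\Delta=-1$ at fixed $\varepsilon$.

Split the integrals as in Lemma 7, and rescale by $\sqrt\Delta$ at this nondegenerate minimum. The term with $i=j$ dominates. Since $\operatorname{fp}\int_1^\infty(s^2-1)^{-j-3/2}ds$ has the sign $(-1)^{j+1}$, we get

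$$\partial_u^j\partial_a\mathcal T=\varepsilon^{-1/2}\Delta^{-j-1}(c_j+o(1)),\qquad c_j>0,$$

as $(\Delta,\varepsilon,F)\to(0,0,F_0)$. Integrating in $a$ gives $f_1\asymp\varepsilon^{1/2}\Delta^{-1}$ and $f_1'\asymp\varepsilon^{1/2}\Delta^{-2}$. So (Z) applies for small $\Delta$. This proves part 1. ∎

## 7. Proof of Theorem A

By (K1) and the compactness of $[-7,2]\times[0,4]$, it suffices to bound the number of critical periods in a neighbourhood of each parameter. Off the two exceptional segments this follows from (K2) and the bound on compact parts, as explained in [MV]. Near $\{-1\}\times[0,1]$ and near $(0,0)$ it follows from Theorem C.

It remains to treat $(0,F_0)$ with $0<F_0\le2$. For $D\ge0$, use Proposition 6(1) if $F_0<1$, and Theorem B if $F_0\ge1$. For $D<0$, the parameters with $\frac12\le F\le1$ have no critical periods, by Corollary 5(1). The other parameters with $D<0$ are covered as follows, for a suitable threshold $\sigma_0>0$.

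| Parameters | Orbits with $\sigma<\sigma_0$ | Orbits with $\sigma\ge\sigma_0$ |
|---|---|---|
| $0<F_0<\frac13$ | Proposition 3(c) | Proposition 6(2) |
| $\frac13\le F_0\le\frac12$, $F<\frac12$ | Corollary 5(2) | Proposition 6(2) |
| $F_0=1$, $F>1$ (with $\sigma_0=1$) | Proposition 3(d) | Corollary 5(3) |
| $1<F_0\le\frac32$ | Proposition 3(d) | Proposition 6(2) |
| $F_0>\frac32$ | Theorem B | Theorem B |

So the number of critical periods is locally bounded at every parameter, and hence bounded. ∎
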